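\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand\N{\mathbb{N}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\PP{\mathbb{P}}
\newcommand\cN{\mathcal{N}}
\newcommand\cL{\mathcal{L}}
\newcommand\cO{\mathcal{O}}
\newcommand\cU{\mathcal{U}}
\newcommand\fp{\mathfrak{p}}
\newcommand\eps{\varepsilon}

\title[Moment problems and degree bounds]{Unrestricted moment problems and degree bounds for sums of squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K\subseteq\R^d$, $d\geq 2$, be a set with non-empty interior defined by polynomial inequalities $g_1\geq0,\ldots,g_r\geq0$. We prove that the preordering generated by the $g_j$ is stable, that is, has degree bounds for sums of squares representations, if and only if the moments of a Schwartz function supported in $K$ can be prescribed arbitrarily. Both properties are characterized by a numerical condition on finitely many divisors at infinity. When they hold, \emph{every} representation obeys a linear degree bound. When they fail, the truncations of the preordering in high degree have no semidefinite representation at all.
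\end{abstract}

\maketitle

\section{Introduction}
Boas \cite{Boas} discovered that the Stieltjes moment problem has a solution for arbitrary data once signed measures are admitted. Dur\'an \cite{Duran} showed that the solution may be taken to be a Schwartz function. In several variables, the validity of such statements depends on the prescribed support. Let $K\subseteq\R^d$ be closed. Following Debrouwere \cite{Deb}, we call the \emph{unrestricted $K$-moment problem solvable in $\mathcal S(\R^d)$} if for all real numbers $c_\alpha$, $\alpha\in\N^d$, the system
$$
\int_{\R^d}x^\alpha\varphi(x)\,dx=c_\alpha,\qquad \forall\alpha\in\N^d,
$$
has a solution $\varphi\in\mathcal S(\R^d)$ supported in $K$. Solvability in the space $\mathcal M_{\rm pol}(\R^d)$ of signed Radon measures with finite absolute moments is defined likewise. For $k,n\in\N$, let $\cN_{k,n}(K)$ be the space of real polynomials $f$ such that
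$$
\sup_{x\in K}\frac{|f(x)|\,d_K(x)^k}{(1+|x|)^n}<\infty,\qquad\text{where } d_K(x)=\min\{1,d(x,\partial K)\},
$$
and set $\cN_n(K)=\cN_{0,n}(K)$. Schm\"udgen and Debrouwere recently obtained the following criteria.

\begin{theorem}\label{known} Let $K\subseteq\R^d$ be closed.
\begin{enumerate}[(1)]
\item \cite[Theorem 5]{Sch25} The unrestricted $K$-moment problem is solvable in $\mathcal M_{\rm pol}(\R^d)$ if and only if $K$ is Zariski dense and all $\cN_n(K)$ are finite-dimensional.
\item \cite[Theorem 1.2]{Deb} If $K=\overline{\operatorname{int}K}$, it is solvable in $\mathcal S(\R^d)$ if and only if all $\cN_{k,n}(K)$ are finite-dimensional.
\end{enumerate}
\end{theorem}

These conditions are delicate, even for semialgebraic sets. Mondal and Netzer \cite{MN} found a regular closed semialgebraic set $K\subseteq\R^2$ such that $\cN_0(K)=\R$ while $\cN_1(K)$ is infinite-dimensional.

The spaces $\cN_n(K)$ also occur in connection with the moment problem for positive measures. Let $K=\{g_1\geq0,\ldots,g_r\geq0\}$, with non-zero polynomials $g_j$. The \emph{preordering} $T$ generated by the $g_j$ consists of the finite sums
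\begin{equation}\label{rep}
f=\sum_{e\in\{0,1\}^r}\sum_i s_{e,i}^2\,g^e,\qquad g^e=g_1^{e_1}\cdots g_r^{e_r},
\end{equation}
with polynomials $s_{e,i}$. It is \emph{stable} if each $f\in T$ has \emph{some} representation \eqref{rep} in which the degrees of the $s_{e,i}$ are bounded in terms of $\deg f$ only. This notion is due to Powers and Scheiderer \cite{PowS}. It turns membership in $T$ into a semidefinite program, and it is the standard tool for showing that positivity on $T$ does not characterize moment functionals.

Sufficient conditions for stability were given by Powers and Scheiderer \cite{PowS}, Kuhlmann and Marshall \cite{KM}, Netzer \cite{Netzer}, Vinzant \cite{Vinzant}, and Plaumann and Scheiderer \cite{PS16}. For sets with non-empty interior they work by limiting the cancellation in \emph{all} representations, which is possible when the $\cN_n(K)$ are finite-dimensional; see \cite{MN}. In the other direction, Scheiderer \cite{S05} proved that $T$ is not stable if $\dim K\geq2$ and every linear functional that is non-negative on $T$ comes from a positive measure on $K$. This applies, for instance, to compact $K$. To our knowledge, no necessary and sufficient condition was known.

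We address two questions: \emph{which semialgebraic sets satisfy the conditions of Theorem \ref{known}, and which preorderings are stable?} They turn out to have the same answer.

Let $K\subseteq\R^d$ be a closed semialgebraic set with non-empty interior. Blow up $\PP^d$ until the hyperplane at infinity and the hypersurfaces used to describe $K$ have simple normal crossings. Let $E_1,\ldots,E_s$ be the components at infinity that are missed by the closure of the full-dimensional part of $K$. They form an \emph{exceptional family}, in the sense of Boucksom \cite{Bou}, if no non-zero combination $\sum a_iE_i$ with $a_i\geq0$ lies in the closed movable cone. Precise definitions are given in Section \ref{sect-div}. For $d=2$, the condition says that the intersection matrix $(E_i\cdot E_j)$ is negative definite.

\begin{theorem}\label{main-mom} Let $d\geq2$ and let $K\subseteq\R^d$ be a closed semialgebraic set with non-empty interior. The following are equivalent:
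\begin{enumerate}[(1)]
\item The unrestricted $K$-moment problem is solvable in $\mathcal S(\R^d)$.
\item The unrestricted $K$-moment problem is solvable in $\mathcal M_{\rm pol}(\R^d)$.
\item There is $c>0$ such that $\deg f\leq cn$ for all $n\geq1$ and $f\in\cN_n(K)$.
\item $E_1,\ldots,E_s$ is an exceptional family.
\end{enumerate}
\end{theorem}

Recall that a \emph{spectrahedral shadow} is an affine image of an affine section of a cone of positive semidefinite matrices. Our main result is:

\begin{theorem}\label{main-stab} Let $d\geq2$, suppose that $K=\{g_1\geq0,\ldots,g_r\geq0\}\subseteq\R^d$ has non-empty interior, and let $T$ be the preordering generated by the non-zero polynomials $g_j$. Set $T_N=\{f\in T\mid\deg f\leq N\}$. The following are equivalent:
\begin{enumerate}[(1)]
\item The unrestricted $K$-moment problem is solvable in $\mathcal S(\R^d)$.
\item There is $c>0$ such that $\deg s_{e,i}\leq c(\deg f+1)$ in every representation \eqref{rep}.
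\item $T$ is stable.
\item $T_N$ is a spectrahedral shadow for all $N\in\N$.
\item For all $N\in\N$, $T_N$ is contained in a spectrahedral shadow consisting of polynomials that are non-negative on $K$.
\end{enumerate}
\end{theorem}

Thus stability depends only on the behaviour of the set $K$ at infinity, and not on the inequalities describing it. Moreover, a degree bound for some representation, however weak, forces a linear bound for all of them. We shall prove the corresponding statements for Zariski dense subsets of an arbitrary irreducible real variety of dimension at least two.

The substance of Theorem \ref{main-stab} is the implication $(5)\Rightarrow(1)$. Its key ingredient is a Positivstellensatz in which the denominator and the exponent are uniform over the possibly infinite-dimensional space $\cN_n(K)$:

\begin{theorem}\label{main-pos} Let $K$ and $T$ be as in Theorem \ref{main-stab}. There are a polynomial $p\neq0$ and $c\in\N$ such that for all $n\in\N$ and $f\in\cN_n(K)$ there is $C>0$ with
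$$
C(1+|x|^2)^{n+c}-p^2f^2\in T.
$$
\end{theorem}

This takes over the role that the archimedean property \cite{Sch91} plays for compact sets. If the moment problem is not solvable, we find an affine curve, on which $K$ is bounded, whose regular functions extend with a fixed order of growth on $K$. A thin tube around this curve resembles a strip, where all non-negative polynomials have sums of squares representations by a theorem of Marshall \cite{Marshall}. Theorem \ref{main-pos} absorbs the errors made in transplanting these representations, and a degeneration to the Motzkin polynomial finishes the proof.

Several tools are borrowed. Measuring growth by pole orders on a completion adapted to $K$ goes back to \cite{PowS,PS12}. The link between exceptional families and finite-dimensionality in Theorem \ref{main-mom} is a version of Nakayama's description of divisors of numerical dimension zero \cite[Chapter V]{Nak}, although we prove it directly. The use of Koszul complexes follows the algebraic proof of Skoda's theorem \cite[Section 9.6]{Laz}. The obstruction to semidefinite representability, and the rescaling that exploits it, are due to Scheiderer \cite{S05,S18}.

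Section \ref{sect-div} introduces the divisors $E_i$, and Section \ref{sect-curve} constructs the curve. Theorems \ref{main-mom}, \ref{main-pos}, and \ref{main-stab} are proved in Sections \ref{sect-mom}, \ref{sect-pos}, and \ref{sect-stab}, respectively. Section \ref{sect-ex} contains examples.

\section{The divisors at infinity}\label{sect-div}
Here we fix the setting for the rest of the paper and express growth on $K$ through pole orders.

Let $V\subseteq\mathbb A^\ell$ be an integral affine variety over $\R$ of dimension $d\geq2$, with coordinate ring $A$ and function field $F$. Let $A_n\subseteq A$ be the image of the polynomials of degree at most $n$, let $\deg f$ be the least $n\in\N$ with $f\in A_n$, and put $q=1+x_1^2+\cdots+x_\ell^2$. Let $K\subseteq V(\R)$ be a closed, Zariski dense set given by a Boolean combination of sign conditions on $g_1,\ldots,g_r\in A\setminus\{0\}$. We write $\cN_n(K)$ for the space of all $f\in A$ such that $f^2/q^n$ is bounded on $K$.

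By Hironaka's theorem, there are a smooth projective variety $X$ over $\R$, a birational morphism $\pi:X\to\overline V\subseteq\PP^\ell$, and a simple normal crossing divisor $B$ containing the supports of all $\operatorname{div}g_j$ and of the pull-back $H$ of the hyperplane at infinity. Unlike \cite{PS12}, we allow blow-ups in the affine part. The set
$$
G=\{\xi\in X(\R)\setminus B\mid\pi(\xi)\in K\}
$$
is open and non-empty. In particular, $X$ is geometrically irreducible. Let $\overline G$ be the Euclidean closure of $G$, which is compact. We denote by $E_1,\ldots,E_s$ the prime components of $H$ (over $\R$) that do not meet $\overline G$, and set $E=E_1+\cdots+E_s$.

The \emph{movable cone} is the closure, in the space of numerical classes of $\R$-divisors, of the classes of $\Q$-divisors having a multiple whose linear system is non-empty and without fixed components. The family $E_1,\ldots,E_s$ is \emph{exceptional} if no non-zero effective $\R$-divisor supported on $E$ has its class in this cone. The empty family is exceptional.

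For a divisor $L$ and an open set $U\subseteq X$, we view $H^0(U,L)$ as the subspace of $F$ defined by $\operatorname{div}f+L\geq0$ on $U$. Set
$$
\cL_n=A\cap H^0(X\setminus E,nH),\qquad n\in\N.
$$
Then $A_n\subseteq\cL_n$ and $\cL_k\cL_n\subseteq\cL_{k+n}$.

\begin{lemma}\label{denom}\leavevmode
\begin{enumerate}[(1)]
\item There is $c_0\in\N$ such that $A\cap H^0(X,nH)\subseteq A_{n+c_0}$ for all $n\in\N$.
\item For each divisor $L$, the $A$-module $H^0(X\setminus H,L)$ is finitely generated. If $a\in A$ multiplies it into $A$, there is $c\in\N$ such that, for all $n\in\N$,
$$
aH^0(X\setminus E,L+nH)\subseteq\cL_{n+c},\qquad aH^0(X,L+nH)\subseteq A_{n+c}.
$$
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The ring $\widetilde S=\bigoplus_n H^0(X,nH)$ is a finite module over the homogeneous coordinate ring $S=\bigoplus_nA_n$ of $\overline V$. An element of $A\cap H^0(X,nH)$ gives a class in $\widetilde S/S$ that is killed by a power of the homogenizing variable $x_0$. Such classes form a finitely generated submodule, so a single power $x_0^{c_0}$ kills them all.

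(2) The first assertion holds because $X\setminus H\to V$ is proper. The second follows by comparing pole orders along the components of $H$ and using (1).
\end{proof}

\begin{lemma}\label{growth} There is $a\in A\setminus\{0\}$ such that $\cN_n(K)\subseteq\cL_n$ and $a\cL_n\subseteq\cN_{n+\deg a}(K)$ for all $n\in\N$.
\end{lemma}
\begin{proof}
At each real point of $X$, the function $1/q$ is a unit times the square of a local equation of $H$. Hence, for $f\in\cL_n$, the function $f^2/q^n$ is regular at all points of $\overline G$, and so is bounded on $\pi(G)$. The set $K\setminus\pi(G)$ is not Zariski dense. Any $a\neq0$ vanishing on it gives the second inclusion.

If $f\in A\setminus\cL_n$, then $f^2/q^n$ has a pole along a component $\Gamma$ of $H$ that meets $\overline G$. Near a point of $\Gamma\cap\overline G$, choose coordinates in which $B$ is a union of coordinate hyperplanes. Each $g_j$ has constant sign on each open orthant, so $G$ locally contains an orthant. Thus $\Gamma\cap\overline G$ has interior points in $\Gamma(\R)$ and is Zariski dense in $\Gamma$. Near a point of it that lies on no other component of $\operatorname{div}(f^2/q^n)$, the function $f^2/q^n$ is unbounded on $G$. Therefore $f\notin\cN_n(K)$.
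\end{proof}

For $f\in A$, let $m(f)\geq0$ be the largest pole order of $f$ along the $E_i$.

\begin{lemma}\label{linear} The family $E_1,\ldots,E_s$ is exceptional if and only if there is $c\in\N$ such that
\begin{equation}\label{lin}
m(f)\leq cn,\qquad\forall n\geq1,\ f\in\cL_n.
\end{equation}
\end{lemma}
\begin{proof}
$\Rightarrow$: Suppose that $f_i\in\cL_{n_i}$, $n_i\geq1$, and $m(f_i)/n_i\to\infty$. The polar divisor $P_i$ of $f_i$ moves without fixed components. A subsequence of $P_i/m(f_i)$ converges to a non-zero effective $\R$-divisor supported on $E$, whose class is then movable.

$\Leftarrow$: Suppose that $\Delta=\sum a_iE_i\geq0$ is movable, with $a_1>0$, say. As $H$ is big, there are an ample divisor $D$ and $b\geq1$ in $\N$ with $D\leq bH$. Let $b'$ be the coefficient of $E_1$ in $D$, and let $\eps>0$ be rational. Choose a $\Q$-divisor $\Delta'\geq\Delta$ supported on $E$, and a $\Q$-divisor $M$ with a multiple that moves without fixed components, both numerically so close to $\Delta$ that $\Delta'+\eps D-M$ is ample. For all sufficiently divisible $k$, the system $|k(\Delta'+\eps D)|$ has no fixed components. This yields $f_k\in H^0(X\setminus E,k\eps bH)$ with
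$$
-\operatorname{ord}_{E_1}f_k\geq k(a_1+\eps b').
$$
By Lemma \ref{denom}(2), $af_k\in\cL_{k\eps b+c'}$ with $a\neq0$ and $c'$ independent of $k$. Applying \eqref{lin} and letting $k\to\infty$, we obtain $a_1+\eps b'\leq c\eps b$. This is false for small $\eps$.
\end{proof}

\section{Extension and division along a curve}\label{sect-curve}
This section shows that, if the family is not exceptional, a polynomial ring on a suitable curve can be extended to $X$ with a fixed order of growth. We use the following form of the Kawamata--Viehweg theorem, which holds over $\R$ by base change.

\begin{theorem}\cite[Theorem 9.1.18]{Laz}\label{KV} Let $X'$ be a smooth projective variety with canonical divisor $\omega'$. If $D$ is a nef and big $\Q$-divisor whose fractional part has simple normal crossing support, then $H^i(X',\omega'+\lceil D\rceil)=0$ for all $i>0$.
\end{theorem}

Fix an effective very ample divisor $\Lambda$ and a canonical divisor $\omega$ on $X$ such that $\Lambda-E$ is base point free and $\omega+\Lambda\geq0$. Let $\mu:X'\to X$ be a birational morphism with $X'$ smooth and projective. Let $\omega'\geq\mu^*\omega$ be the divisor on $X'$ of the rational form defining $\omega$. For a nef $\Q$-divisor $R$ on $X'$ whose fractional part has simple normal crossing support, put
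$$
\mathcal W_k(R)=\cO_{X'}(\omega'+\lceil R\rceil+k\mu^*\Lambda),\qquad W_k(R)=H^0(X',\mathcal W_k(R))\subseteq F.
$$
For $k\geq1$ we have
\begin{equation}\label{sandwich}
H^0(X',\lceil R\rceil)\subseteq W_k(R)\subseteq H^0(X,\omega+\lceil\mu_*R\rceil+k\Lambda).
\end{equation}

\begin{lemma}\label{koszul} Let $y_1,\ldots,y_e\in H^0(X,\Lambda)$, $e\leq d+1$. Suppose that, as sections of $\cO_{X'}(\mu^*\Lambda)$, they have a zero scheme $Y'$ of codimension $e$ (empty if $e=d+1$). For $k\geq e+1$, the restriction map $W_k(R)\to H^0(Y',\mathcal W_k(R)|_{Y'})$ is surjective, with kernel $\sum_jy_jW_{k-1}(R)$.
\end{lemma}
\begin{proof}
The Koszul complex
$$
0\to\mathcal W_{k-e}(R)\to\cdots\to\mathcal W_{k-1}(R)^{\oplus e}\to\mathcal W_k(R)\to\mathcal W_k(R)|_{Y'}\to0
$$
is exact. By Theorem \ref{KV}, the sheaves $\mathcal W_j(R)$, $j\geq1$, have no higher cohomology. Hence the complex of global sections is exact.
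\end{proof}

Call a curve $Y\subseteq X$ \emph{admissible} if it has the following properties:
\begin{itemize}
\item $Y$ is smooth and geometrically irreducible, and is the zero scheme of sections $y_1,\ldots,y_{d-1}\in H^0(X,\Lambda)$.
\item $Y$ meets $G$.
\item The generic point of $Y$ lies outside the supports of $\omega$ and $\Lambda$, and $\pi$ is a local isomorphism there.
\end{itemize}
The local ring $\cO$ of $X$ along $Y$ is then the localization of $A$ at a prime ideal $\fp$, and its maximal ideal is generated by the $y_j$. A subspace $S\subseteq\cO$ is called \emph{tame} if $aS\subseteq\cL_n$ for some $a\in A\setminus\fp$ and $n\in\N$. Finite-dimensional subspaces are tame. If $S,S'$ are tame and $\theta\in\cO$, then $S+S'$ and $\theta S$ are tame.

\begin{proposition}\label{curve} Suppose that $E_1,\ldots,E_s$ is not exceptional, and let $\mathcal Z$ be a countable family of proper Zariski closed subsets of $X$. There are an admissible curve $Y$ contained in no member of $\mathcal Z$, a non-constant $t\in\R(Y)$ with $|t|\leq1$ on $Y\cap G$, a tame subspace $S\subseteq\cO$, and a linear map $\lambda:\R[\tau]\to S$ such that, for all $u,v\in\R[\tau]$,
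\begin{equation}\label{lift}
\lambda(u)|_Y=u(t),\qquad \lambda(u)\lambda(v)-\lambda(uv)\in\sum_{j=1}^{d-1}y_jS.
\end{equation}
\end{proposition}
\begin{proof}
By Lemma \ref{linear}, after renumbering the components of $E$, there are $n_i\geq1$ and $f_i\in\cL_{n_i}$, $i\in\N$, whose pole orders $m_i$ along $E_1$ satisfy $m_i/n_i\to\infty$. Choose $\mu_i:X_i\to X$ as above such that $f_i$ is a morphism $X_i\to\PP^1$ and $\mu_i^*H$ has simple normal crossing support. The polar divisor $P_i$ of $f_i$ on $X_i$ is nef and supported on $\mu_i^*H$. Each $\mu_i$ is an isomorphism over the complement of a closed set $Z_i\subseteq X$ of codimension at least two.

The tuples $(y_1,\ldots,y_{d-1})$ with a common zero in $G$ include a non-empty Euclidean open set, by the implicit function theorem. By the theorems of Bertini and Baire, one of them defines an admissible curve $Y$ that avoids every $Z_i$ and lies in no member of $\mathcal Z$. As $\Lambda$ is ample, $Y$ meets $E_1$, so the curve $Y\setminus E_1$ is affine. Let $t$ be a non-constant regular function on it. Since $\overline G$ is compact and misses $E_1$, we may scale $t$ so that $|t|\leq1$ on $Y\cap G$.

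Define the effective divisors
$$
L_i=\omega+\lceil\mu_{i*}P_i/n_i\rceil+d\Lambda,\qquad L=\omega+H+d\Lambda.
$$
Then $L_i\geq(m_i/n_i)E_1$, while $L_i\leq L$ on $X\setminus E$. Set $S=H^0(X\setminus E,4L)$. The finitely generated $A$-module $H^0(X\setminus H,4L)$ lies in $\cO$, so it has a common denominator outside $\fp$. Hence $S$ is tame by Lemma \ref{denom}(2).

Passing to a subsequence, we may assume that $L_i|_Y$ is base point free and $t^i\in H^0(Y,L_i|_Y)$ for every $i$. Put $U_i=W_d(P_i/n_i)$. By \eqref{sandwich}, $1\in U_i\subseteq H^0(X,L_i)\subseteq S$. By Lemma \ref{koszul}, $U_i$ restricts onto $H^0(Y,L_i|_Y)$. In particular, $U_i$ generates $\cO_X(L_i)$ at all points of $Y$. Choose $\lambda(\tau^i)\in U_i$ with restriction $t^i$, and extend $\lambda$ linearly.

By bilinearity, it remains to show that
$$
w=\lambda(\tau^i)\lambda(\tau^k)-\lambda(\tau^{i+k})
$$
belongs to $\sum_jy_jS$. Let $D=L_i+L_k+L_{i+k}$, and let $U\subseteq H^0(X,D)$ be the span of the products $U_iU_kU_{i+k}$. Each factor contains $1$, so $w\in U$. The system $U$ has no base points on $Y$. We can therefore resolve its base ideal by a morphism $\mu:X'\to X$ that is an isomorphism over a neighbourhood of $Y$. The moving part $R\leq\mu^*D$ is a nef integral divisor, equals $\mu^*D$ near $Y$, and satisfies $U\subseteq H^0(X',R)\subseteq W_d(R)$. As $w|_Y=0$, Lemma \ref{koszul} gives $w\in\sum_jy_jW_{d-1}(R)$. Finally,
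$$
W_{d-1}(R)\subseteq H^0(X,\omega+D+(d-1)\Lambda)\subseteq S. \qedhere
$$
\end{proof}

\section{The unrestricted $K$-moment problem on semialgebraic sets}\label{sect-mom}
We can now decide when the spaces $\cN_n(K)$ are finite-dimensional.

\begin{theorem}\label{gen-mom} In the setting of Section \ref{sect-div}, the following are equivalent:
\begin{enumerate}[(1)]
\item $\cN_n(K)$ is finite-dimensional for all $n\in\N$.
\item There is $c\in\N$ such that $\cN_n(K)\subseteq A_{cn}$ for all $n\geq1$.
\item $E_1,\ldots,E_s$ is an exceptional family.
\end{enumerate}
In particular, $(3)$ does not depend on the choice of $X$.
\end{theorem}
\begin{proof}
$(3)\Rightarrow(2)$: Lemmas \ref{growth} and \ref{linear} give $\cN_n(K)\subseteq H^0(X,(c+1)nH)$ for $n\geq1$. Now apply Lemma \ref{denom}(1).

$(2)\Rightarrow(1)$: Clear.

$(1)\Rightarrow(3)$: If (3) fails, Proposition \ref{curve} provides a tame space of infinite dimension, since $\lambda$ is injective. Hence some $\cL_n$ is infinite-dimensional, and (1) fails by Lemma \ref{growth}.
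\end{proof}

\begin{proof}[Proof of Theorem \ref{main-mom}]
Statements (2), (3), and (4) are equivalent by Theorems \ref{known}(1) and \ref{gen-mom}. Let $K'=\overline{\operatorname{int}K}$. A continuous function is supported in $K$ if and only if it is supported in $K'$. By Theorem \ref{known}(2), statement (1) therefore means that all $\cN_{k,n}(K')$ are finite-dimensional. As $\cN_n(K)\subseteq\cN_{0,n}(K')$, this implies (2).

Conversely, $g=g_1\cdots g_r$ vanishes on $\partial K$, hence on $\partial K'$ and on $K\setminus K'$. By the mean value theorem, $|g(x)|\leq Cd_{K'}(x)(1+|x|)^{\deg g}$ on $K'$. Thus
$$
g^{k+1}\cN_{k,n}(K')\subseteq\cN_{n+(k+1)\deg g}(K),
$$
and (2) implies (1).
\end{proof}

\section{A uniform Positivstellensatz}\label{sect-pos}
In this section and the next, $K=\{g_1\geq0,\ldots,g_r\geq0\}\subseteq V(\R)$ is Zariski dense and $T\subseteq A$ is the preordering generated by the $g_j$. Thus $G$ is the set of points of $X(\R)\setminus B$ where all $g_j$ are positive.

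We need a standard consequence of the Krivine--Stengle theorem \cite[Corollary 4.4.3]{BCR}.

\begin{lemma}\label{artin} Let $Z$ be $X$ or an admissible curve. If $\varphi\in\R(Z)$ is non-negative at all points of $Z\cap G$ where it is defined, then $\varphi$ has a representation \eqref{rep} with $s_{e,i}\in\R(Z)$.
\end{lemma}

By Lemma \ref{growth}, the next result contains Theorem \ref{main-pos}.

\begin{theorem}\label{gen-pos} There are $p\in A\setminus\{0\}$ and $c\in\N$ such that for all $n\in\N$ and $f\in\cL_n$ there is $C>0$ with $Cq^{n+c}-p^2f^2\in T$.
\end{theorem}
\begin{proof}
We apply one fixed inequality repeatedly to lower the pole order along $E$. Let $(h_i)$ and $(h_i')$ be bases of $H^0(X,\Lambda)$ and $H^0(X,\Lambda-E)$. As $\Lambda-E$ is base point free, $\sum h_i^2/\sum h_i'^2$ is regular at every real point outside $E$. It is thus bounded on $\overline G$ by some $C_0>0$. Lemma \ref{artin} gives $p_0\in A\setminus\{0\}$ with
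\begin{equation}\label{basic}
p_0^2\Big(C_0\sum_ih_i'^2-\sum_ih_i^2\Big)\in T.
\end{equation}
Let $L=\omega+(d+2)\Lambda$, choose $a\in A\setminus\{0\}$ with $aH^0(X\setminus H,L)\subseteq A$, and put $p=p_0a$. By Lemma \ref{denom}(2), there is $c\in\N$ such that
\begin{equation}\label{start}
pH^0(X,L+nH)\subseteq A_{n+c},\qquad\forall n\in\N.
\end{equation}

Now fix $n\in\N$ and $f\in\cL_n$. Let $\mathcal B$ be the set of all $v\in A$ such that $Cq^{n+c}-v^2\in T$ for some $C>0$. It is a vector space, because $2v^2+2w^2-(v+w)^2$ is a square. It contains all monomials of degree at most $n+c$, and hence $A_{n+c}$. We must show that $pf\in\mathcal B$.

Choose $m\geq1$ with $f\in H^0(X,nH+mE)$. Choose $\mu:X'\to X$ such that $f$ is a morphism $X'\to\PP^1$ and $\mu^*H$ has simple normal crossing support. The polar divisor $P$ of $f$ on $X'$ is nef, and $P\leq\mu^*(nH+mE)$. The $\Q$-divisors
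$$
R_j=\frac jmP+\Big(1-\frac jm\Big)n\mu^*H,\qquad j=0,\ldots,m,
$$
are nef and supported on $\mu^*H$. By \eqref{sandwich}, $a$ multiplies all the spaces $W_{d+1}(R_j)\subseteq W_{d+2}(R_j)$ into $A$. For $j\geq1$ we have $R_j-R_{j-1}\leq\mu^*E$, so $\lceil R_j\rceil-\mu^*E\leq\lceil R_{j-1}\rceil$. Consequently,
\begin{equation}\label{down}
h_i'W_{d+1}(R_j)\subseteq W_{d+2}(R_{j-1}).
\end{equation}
Lemma \ref{koszul}, applied to $d+1$ sections of $\Lambda$ without common zeros, gives
\begin{equation}\label{generate}
W_{d+2}(R_j)=\sum_ih_iW_{d+1}(R_j).
\end{equation}

We prove by induction on $j$ that $pW_{d+2}(R_j)\subseteq\mathcal B$. For $j=0$ this follows from \eqref{sandwich} and \eqref{start}. Let $j\geq1$ and $u\in W_{d+1}(R_j)$. Multiplying \eqref{basic} by the square of $au\in A$, we get
$$
C_0\sum_i(ph_i'u)^2-\sum_i(ph_iu)^2\in T.
$$
By \eqref{down} and the induction hypothesis, all $ph_i'u$ lie in $\mathcal B$. Hence $Cq^{n+c}-\sum_i(ph_iu)^2\in T$ for some $C>0$. As all $ph_iu$ belong to $A$, each of them lies in $\mathcal B$. In view of \eqref{generate}, this completes the induction.

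Finally, $f\in H^0(X',P)\subseteq W_{d+2}(R_m)$, so $pf\in\mathcal B$.
\end{proof}

\section{Stability of preorderings}\label{sect-stab}
Set $T_N=T\cap A_N$. Together with Theorem \ref{main-mom}, the following result implies Theorem \ref{main-stab}.

\begin{theorem}\label{gen-stab} The following are equivalent:
\begin{enumerate}[(1)]
\item $E_1,\ldots,E_s$ is an exceptional family.
\item There is $c>0$ such that $\deg s_{e,i}\leq c(\deg f+1)$ in every representation \eqref{rep} with $s_{e,i}\in A$.
\item $T$ is stable.
\item $T_N$ is a spectrahedral shadow for all $N\in\N$.
\item For all $N\in\N$, $T_N$ is contained in a spectrahedral shadow $\mathcal C_N\subseteq A$ whose elements are non-negative on $K$.
\end{enumerate}
\end{theorem}

The proof requires three auxiliary results. For a space $\cU$ of functions, $\Sigma\cU^2$ denotes the set of finite sums of squares of its elements.

\begin{theorem}[Marshall \cite{Marshall}]\label{strip} Every $\Phi\in\R[\tau,\eta]$ that is non-negative on $[-1,1]\times\R$ can be written as
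$$
\Phi=\sum_i\sigma_i^2+(1-\tau^2)\sum_i\rho_i^2,\qquad\sigma_i,\rho_i\in\R[\tau,\eta].
$$
\end{theorem}

Here $\sigma_i$ and $\rho_i$ have degree at most $\frac12\deg_\eta\Phi$ in $\eta$, since leading coefficients cannot cancel for $|\tau|<1$. No bound on their degrees in $\tau$ is asserted.

The next lemma is a local form of Scheiderer's criterion \cite[Section 3]{S18}; see also \cite{Fawzi}. We include the short proof.

\begin{lemma}\label{shadow} Let $\mathcal C\subseteq A$ be a non-empty spectrahedral shadow whose elements are non-negative on $K$. There is a proper Zariski closed set $Z\subseteq X$ such that each point of $G\setminus Z$ has a neighbourhood carrying a finite-dimensional space $\cU$ of real analytic functions with $\mathcal C\subseteq\Sigma\cU^2$ there.
\end{lemma}
\begin{proof}
Write $\mathcal C=\{\phi(Q)\mid Q\in\mathcal A,\ Q\succeq0\}$, where $\mathcal A$ is an affine space of symmetric matrices and $\phi$ is affine. Passing to a face of the positive semidefinite cone, we may assume that $\mathcal A$ contains a positive definite matrix. By semidefinite duality, for each $\xi\in G$ there are a square matrix $M(\xi)$ and a real number $\beta(\xi)$ with
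$$
\phi(Q)(\xi)=\operatorname{tr}\big(M(\xi)QM(\xi)^t\big)+\beta(\xi)^2,\qquad\forall Q\in\mathcal A.
$$
We can choose $M$ and $\beta$ to be semialgebraic. They are then analytic outside a proper Zariski closed set. For $Q\succeq0$, the trace is the sum of the squares of the entries of $MQ^{1/2}$. So we let $\cU$ be spanned by $\beta$ and the entries of $M$.
\end{proof}

Let $I\subseteq\R$ be an open interval and $J\subseteq\R^e$ an open cube centred at $0$. The \emph{initial form} of a non-zero analytic function $u(z,y)$ on $I\times J$ is the lowest non-zero homogeneous term of its Taylor expansion in $y$. It is analytic in $z$ and polynomial in $y$.

\begin{lemma}\label{degen} Let $\cU$ be a finite-dimensional space of analytic functions on $I\times J$, and let $\cU_0$ be the span of their initial forms. Then $\dim\cU_0=\dim\cU$. If $f_\eps\in\Sigma\cU^2$ and $f_\eps(z,\eps y)\to f_0(z,y)$ locally uniformly on $I\times\R^e$ as $\eps\to0^+$, then $f_0\in\Sigma\cU_0^2$.
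\end{lemma}
\begin{proof}
Choose a basis $(u_i)$ adapted to the filtration of $\cU$ by the order of vanishing along $y=0$. Let $\nu_i$ be the order and $u_i^0$ the initial form of $u_i$. The $u_i^0$ form a basis of $\cU_0$, and $u_i^\eps=\eps^{-\nu_i}u_i(z,\eps y)$ tends to $u_i^0$ locally uniformly. Write
$$
f_\eps(z,\eps y)=\sum_{i,j}Q^\eps_{ij}u_i^\eps u_j^\eps,\qquad Q^\eps\succeq0.
$$
Let $\Gamma^\eps$ be the $L^2$ Gram matrix of the $u_i^\eps$ on a fixed compact box. Integration shows that $\operatorname{tr}(Q^\eps\Gamma^\eps)$ is bounded as $\eps\to0^+$. Since $\Gamma^\eps$ has a positive definite limit, $Q^\eps$ is bounded. Any limit point of $Q^\eps$ represents $f_0$ as an element of $\Sigma\cU_0^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gen-stab}]
$(1)\Rightarrow(2)$: In \eqref{rep} we have $(s_{e,i}g^e)^2\leq fg^e$ on $K$. Hence $s_{e,i}g^e\in\cN_n(K)$ for $n=1+\deg f+\sum_j\deg g_j$, and $s_{e,i}g^e\in A_{cn}$ by Theorem \ref{gen-mom}. Division by $g^e$ changes the pole orders along $H$ by a bounded amount. Now apply Lemma \ref{denom}(1).

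$(2)\Rightarrow(3)$ and $(4)\Rightarrow(5)$: Clear.

$(3)\Rightarrow(4)$: Using Gram matrices, the sums \eqref{rep} with $s_{e,i}$ in a fixed finite-dimensional space form a spectrahedral shadow. By stability, $T_N$ is the intersection of such a set with $A_N$.

$(5)\Rightarrow(1)$: Suppose that (5) holds and (1) fails. Let $Z_N$ be the set associated with $\mathcal C_N$ by Lemma \ref{shadow}, and let $p$ and $c$ be as in Theorem \ref{gen-pos}. Take $Y,t,S,\lambda$ from Proposition \ref{curve} such that $p\notin\fp$ and $Y\not\subseteq Z_N$ for all $N\in\N$.

\emph{Step 1: Lifting the inequality $1-t^2\geq0$.} Apply Lemma \ref{artin} on $Y$ and lift the resulting representation to $\cO$. This gives $\theta\in\cO$ and $b\in A\setminus\fp$ with $\theta|_Y=1-t^2$ and $b^2\theta\in T$. Put $w=1-\tau^2$, and write $\theta-\lambda(w)=\sum_jy_j\theta_j$ with $\theta_j\in\cO$. The space $S'=S+\theta S+\sum_j\theta_jS$ is tame. For $u,v\in\R[\tau]$, \eqref{lift} shows that
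\begin{equation}\label{lift2}
\begin{split}
\theta\lambda(u)\lambda(v)-\lambda(wuv)={}&\theta\big(\lambda(u)\lambda(v)-\lambda(uv)\big)+\big(\theta-\lambda(w)\big)\lambda(uv)\\
&+\big(\lambda(w)\lambda(uv)-\lambda(wuv)\big)\ \in\ \sum_jy_jS'.
\end{split}
\end{equation}
Below, $j$ ranges over $1,\ldots,d-1$ and $k$ over $0,\ldots,4$. By tameness, there are $a_1\in A\setminus\fp$ and $n\in\N$ such that
$$
a_1y_1^kS'\subseteq A,\qquad a_1y_jy_1^k\in A,\qquad ba_1S'\subseteq\cL_n.
$$
Set $a=pba_1\in A\setminus\fp$. Fix $N$ such that $A_N$ contains $q^{n+c}$, all $(ay_jy_1^k)^2$, and all $a^2\lambda(\tau^i)y_1^k$ with $i\leq4$.

\emph{Step 2: Elements of $T_N$.} Let $\Phi\in\R[\tau,\eta]$ be non-negative on $\R^2$ and of degree at most $4$ in each variable. Take $\sigma_i,\rho_i$ from Theorem \ref{strip}, and extend $\lambda$ coefficientwise to a map $\R[\tau][\eta]\to\cO[\eta]$. By \eqref{lift} and \eqref{lift2}, there are $r_{jk}\in S'$ with
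$$
\Psi(\eta):=\sum_i\lambda(\sigma_i)^2+\theta\sum_i\lambda(\rho_i)^2=\lambda(\Phi)(\eta)+2\sum_{j,k}y_jr_{jk}\eta^k.
$$
Since $ar_{jk}\in p\cL_n$, Theorem \ref{gen-pos} gives $C=C(\Phi)>0$ such that $Cq^{n+c}-\sum_{j,k}(ar_{jk})^2\in T$. For $\eps>0$, set $\eta_\eps=y_1/\eps$ and
\begin{equation}\label{feps}
f_\eps=a^2\lambda(\Phi)(\eta_\eps)+\frac1\eps\sum_{j,k}(ay_j\eta_\eps^k)^2+\eps Cq^{n+c}\ \in A_N.
\end{equation}
Expanding the squares shows that
$$
f_\eps=a^2\Psi(\eta_\eps)+\frac1\eps\sum_{j,k}(ay_j\eta_\eps^k-\eps ar_{jk})^2+\eps\Big(Cq^{n+c}-\sum_{j,k}(ar_{jk})^2\Big).
$$
The first term is in $T$ because $b^2\theta\in T$ and $a_1\lambda(\sigma_i)(\eta_\eps),\,a_1\lambda(\rho_i)(\eta_\eps)\in A$. The other two terms are in $T$ as well. Therefore $f_\eps\in T_N\subseteq\mathcal C_N$, with $N$ independent of $\Phi$ and $\eps$.

\emph{Step 3: Two degenerations.} The set $Y\cap G$ is infinite. Choose a point $\xi$ in it, outside $Z_N$ and $\Lambda$, at which $\lambda(1),\ldots,\lambda(\tau^4)$ are regular, $a\neq0$, and $dt\neq0$. Then $z=\lambda(\tau)$ and $y=(y_1,\ldots,y_{d-1})$ are analytic coordinates near $\xi=(z_0,0)$, in which $Y=\{y=0\}$ and $\lambda(\tau^i)(z,0)=z^i$ for $i\leq4$. On a small box $I\times J$ centred at $\xi$, the function $a$ has no zeros, and Lemma \ref{shadow} gives a space $\cU$ with $\mathcal C_N\subseteq\Sigma\cU^2$.

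Fix $\Phi$. After the substitution $y\mapsto\eps y$, the last two terms of \eqref{feps} are $O(\eps)$. Hence
$$
f_\eps(z,\eps y)\longrightarrow a(z,0)^2\,\Phi(z,y_1),\qquad\eps\to0^+,
$$
locally uniformly on $I\times\R^{d-1}$. By Lemma \ref{degen}, the limit lies in $\Sigma\cU_0^2$. Set $y=(\eta,0,\ldots,0)$ and divide by $a(z,0)^2$. We obtain a finite-dimensional space $\cU_1$ of functions on $I\times\R$, analytic in $z$ and polynomial in $\eta$, such that \emph{every} $\Phi$ as in Step 2 belongs to $\Sigma\cU_1^2$.

The Motzkin polynomial $\mathsf M(\tau,\eta)=\tau^4\eta^2+\tau^2\eta^4-3\tau^2\eta^2+1$ is non-negative and is not a sum of squares of polynomials \cite[Section 6.3]{BCR}. For each $\delta>0$, the polynomial
$$
\Phi_\delta(z,\eta)=\mathsf M\big((z-z_0)/\delta,\eta\big)
$$
lies in $\Sigma\cU_1^2$, and $\Phi_\delta(z_0+\delta\tau,\eta)=\mathsf M(\tau,\eta)$. Apply Lemma \ref{degen} again, now scaling $z-z_0$ and keeping $\eta$ fixed. The initial forms of elements of $\cU_1$ with respect to $z-z_0$ are polynomials. Thus $\mathsf M$ is a sum of squares of polynomials, a contradiction.
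\end{proof}

\begin{remark}
Theorem \ref{main-stab} fails for $d=1$: the preordering generated by $1-x^2$ is stable, although it describes a compact set. Nor can preorderings be replaced by quadratic modules, in which products of the $g_j$ are not allowed. The module generated by $x_1-\frac12$, $x_2-\frac12$, $1-x_1x_2$, an example of Jacobi and Prestel \cite{JP}, describes a compact set. It is stable because $1,x_1,x_2,x_1x_2$ have different exponents modulo $2$, so leading monomials never cancel.
\end{remark}

\section{Examples}\label{sect-ex}
We conclude by making the criterion explicit in several situations, beginning with surfaces. Their intersection matrices were related to the ring of bounded polynomials in \cite{PS16}.

\begin{proposition}\label{surf} If $d=2$, the family $E_1,\ldots,E_s$ is exceptional if and only if it is empty or $(E_i\cdot E_j)$ is negative definite.
\end{proposition}
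\begin{proof}
On a surface, the movable cone is the nef cone. A nef divisor $\Delta$ has $\Delta^2\geq0$, so negative definiteness is sufficient. Otherwise, the largest eigenvalue $\kappa$ of the matrix is non-negative. The off-diagonal entries are non-negative, so the Perron--Frobenius theorem gives a non-negative eigenvector $(a_i)$ for $\kappa$. The effective divisor $\Delta=\sum a_iE_i$ satisfies $\Delta\cdot E_i=\kappa a_i\geq0$ for all $i$, and is therefore nef.
\end{proof}

\begin{example}
Take $r=0$, so that $K=V(\R)$, which we assume to be Zariski dense. By Theorem \ref{gen-stab}, sums of squares in $A$ admit degree bounds if and only if the components of $H$ without real points form an exceptional family.
\end{example}

\begin{example}
Let $u_\pm=x_1^3x_2\pm x_1^6-x_1$. The set of Mondal and Netzer mentioned in the introduction is
$$
K=\{x\in\R^2\mid x_1\geq1,\ (u_+-1)(2-u_+)(u_--1)(2-u_-)\leq0\}.
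$$
Since $\cN_1(K)$ is infinite-dimensional \cite[Section 3]{MN}, no finitely generated preordering describing $K$ is stable. Yet $K$ is regular and $\cN_0(K)=\R$. This gives a negative answer to the question, recorded in \cite[Section 4]{CMN}, whether the absence of non-constant bounded polynomials implies stability for such sets.
\end{example}

In dimension three, the criterion already involves a classical interpolation problem. Let $\ell_1,\ldots,\ell_k$, $k\geq1$, be distinct lines through the origin of $\R^3$, also viewed as points of $\PP^2$. Let $\alpha(m)$ be the least degree of a non-zero form vanishing to order at least $m$ at all these points. Their \emph{Waldschmidt constant} is
$$
\widehat\alpha=\inf_{m\geq1}\frac{\alpha(m)}m=\lim_{m\to\infty}\frac{\alpha(m)}m.
$$
For $\gamma=a/b$, with positive integers $a,b$, consider the set
$$
K_\gamma=\Big\{x\in\R^3\ \Big|\ |x|^{2bk}-|x|^{2a}\prod_{i=1}^kd(x,\ell_i)^{2b}\geq0\Big\}.
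$$
Let $T^\gamma$ be the preordering generated by its defining polynomial.

\begin{proposition}\label{horns} The following are equivalent:
\begin{enumerate}[(1)]
\item The unrestricted $K_\gamma$-moment problem is solvable in $\mathcal S(\R^3)$.
\item $T^\gamma$ is stable.
\item $\gamma<\widehat\alpha$.
\end{enumerate}
\end{proposition}
\begin{proof}
Outside a large ball, $K_\gamma$ lies between two sets of the form $\bigcup_i\{d(x,\ell_i)\leq C|x|^{1-\gamma}\}$. Take $\ell_i$ as the first coordinate axis and write $x=(x_1,x')=(\pm\rho,\rho^{1-\gamma}u)$, with $u$ in a disc. The monomial $x_1^{j-|\beta|}x'^\beta$ becomes $\pm\rho^{j-\gamma|\beta|}u^\beta$, and distinct monomials cannot cancel. Hence $f\in\cN_n(K_\gamma)$ if and only if, for each $j$, its homogeneous part of degree $j$ vanishes to order at least $(j-n)/\gamma$ at every $\ell_i$.

If $\gamma<\widehat\alpha$ and $f\in\cN_n(K_\gamma)$ has degree $j>n$, then $j\geq\widehat\alpha(j-n)/\gamma$. Thus $j\leq n\widehat\alpha/(\widehat\alpha-\gamma)$. If $\gamma\geq\widehat\alpha$, a form realizing $\alpha(m)$ has degree at least $m$ and belongs to $\cN_n(K_\gamma)$ with $n=o(m)$. So condition (3) of Theorem \ref{main-mom} holds exactly when $\gamma<\widehat\alpha$. Theorems \ref{main-mom} and \ref{main-stab} finish the proof.
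\end{proof}

\begin{example}
For $k\geq10$ very general lines, $\alpha(m)>m\sqrt k$ for all $m\geq1$. This is Nagata's theorem when $k$ is a square \cite{Nagata}. In general it follows from the recent proof of Nagata's conjecture \cite{OAI}; see also \cite{Tev}. Counting parameters gives $\widehat\alpha\leq\sqrt k$, so the threshold in Proposition \ref{horns} is exactly $\sqrt k$.

For $k=16$ and $\gamma=4$, the strict inequality and the description of $\cN_0(K_4)$ above show that every polynomial bounded on $K_4$ is constant. Nevertheless, the unrestricted $K_4$-moment problem is not solvable, and the associated preordering is not stable.
\end{example}

\end{document}
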